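\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\sm}{{\mathsf m}}
\newcommand{\jb}[1]{\langle #1\rangle}
\let\pa\partial
\let\eps\varepsilon
\let\la\lambda

\begin{document}

\title[Large solutions of the 1D Boltzmann equation]
{Diffusion waves and fluid approximation of the 1D Boltzmann equation with arbitrarily large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

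\begin{abstract}
We determine the large-time behavior of the one-dimensional hard-sphere Boltzmann equation for localized perturbations of a global Maxwellian of arbitrary size. The perturbation is bounded and decays polynomially in space and velocity. The data may contain vacuum and discontinuities. We prove that the perturbation decays at the rate of the heat equation in every $L^p_x$, and converges in $L^1_x$ to a sum of nonlinear diffusion waves of arbitrary mass. The solution also differs from the local Maxwellian of a compressible Navier--Stokes solution by $O(t^{-1/2+\delta_0})$ in $L^1_x$, for every $\delta_0>0$. The quadratic terms are critical and remain large relative to diffusion for all time. We control them by a time-uniform bound on the antiderivatives of the fluid variables, derived from the transversality of the characteristic families. This bound makes the Hopf--Cole transformation available for the full system.
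\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
This paper concerns the Boltzmann equation (BE) for hard spheres in one space dimension,
\begin{equation}\label{BE}
\pa_tF+\xi^1\pa_xF=Q(F,F),\qquad F|_{t=0}=F_0,\qquad (t,x,\xi)\in\R^+\times\R\times\R^3 .
\end{equation}
Here $Q(F,G)=Q^+(F,G)-\frac12(\nu_FG+\nu_GF)$, with
\[
Q^+(F,G)=\int_{\R^3\times S^2}|(\xi-\xi_*)\cdot\Omega|\,F(\xi')G(\xi_*')\,d\xi_*d\Omega,\qquad
\nu_F=2\pi\int_{\R^3}|\xi-\xi_*|F(\xi_*)\,d\xi_* ,
\]
and $\xi'=\xi-[(\xi-\xi_*)\cdot\Omega]\Omega$, $\xi'_*=\xi_*+[(\xi-\xi_*)\cdot\Omega]\Omega$. At spatial infinity the gas is in the equilibrium $\M=(2\pi)^{-3/2}e^{-|\xi|^2/2}$. Put
\[
Lf=2\M^{-1/2}Q(\M,\M^{1/2}f),\qquad \Gamma(f,g)=\M^{-1/2}Q(\M^{1/2}f,\M^{1/2}g).
\]
As in \cite{CWW}, all distributions are even in $\xi^2$ and in $\xi^3$. The kernel of $L$ then has dimension three. Let $\mathbb P_0$ be the orthogonal projection onto it, and $\mathbb P_1=1-\mathbb P_0$. We fix an orthonormal basis $E_1,E_2,E_3$ of the kernel with
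\[
\mathbb P_0\xi^1E_j=\la_jE_j,\qquad (\la_1,\la_2,\la_3)=\big(-\sqrt{5/3},\,0,\,\sqrt{5/3}\big),\qquad \Lambda=\operatorname{diag}(\la_1,\la_2,\la_3).
\]

For small $u\in\R^3$, let $\M_u$ be the Maxwellian for which $\sm(u)=\M^{-1/2}(\M_u-\M)$ satisfies $\mathbb P_0\sm(u)=\sum u_jE_j$. In these coordinates the Euler flux is $\mathcal F_j(u)=\langle\xi^1\sm(u),E_j\rangle_\xi$. We write its nonlinear part as
\[
\cN(u)=\Lambda u-\mathcal F(u),\qquad \cN_i(u)=\sum_{j,l}B_i^{jl}u_ju_l+O(|u|^3).
\]
The compressible Navier--Stokes (NS) system with the hard-sphere transport coefficients reads
\begin{equation}\label{NS}
\pa_t\omega+\pa_x\mathcal F(\omega)=\pa_x\big(\mathcal A(\omega)\pa_x\omega\big),\qquad
\mathcal A_{ij}(0)=\langle\mathbb P_1\xi^1E_i,(-L)^{-1}\mathbb P_1\xi^1E_j\rangle_\xi ;
\end{equation}
see \cite[Section 4]{CWW}. We set $A_j=\mathcal A_{jj}(0)>0$.

\subsection{Notations}
We write $\jb{\xi}=(1+|\xi|^2)^{1/2}$, $w_k=\jb\xi^{-k}$ and $|g|_k=\sup_\xi\jb\xi^k|g|$. The norm of $L^p(\R_x)$ is $\|\cdot\|_p$, and $\|g\|_{p,k}=\|\,|g|_k\|_p$. Functions are Borel measurable, suprema are taken over all points, and kinetic equations hold in integrated form along each characteristic. The Fourier multiplier in $x$ with symbol $a(\eta)$ is $a(D)$, and $*$ is convolution in $x$. Let
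\[
\cL_j=\pa_t+\la_j\pa_x-A_j\pa_x^2,\qquad H_j(t,x)=(4\pi A_jt)^{-1/2}e^{-\frac{(x-\la_jt)^2}{4A_jt}} .
\]
The letters $c$ and $C$ denote positive constants that change from line to line, and $a\lesssim b$ means $a\le Cb$. Constants never depend on time. Unless stated otherwise, they may depend on the solution.

\subsection{Review of previous works}
Near equilibrium, the large-time behavior of \eqref{BE} is well understood. Liu and Yu \cite{LY} constructed the Green's function for hard spheres and described small nonlinear solutions in terms of diffusion waves. Lee, Liu and Yu \cite{LLY} treated the linear problem for hard potentials. The time-asymptotic equivalence of BE and NS goes back to Kawashima, Matsumura and Nishida \cite{KMN} in three dimensions, where the nonlinearity is of lower order. In one dimension it is not. Chang, Wang and Wu \cite{CWW} recently proved the equivalence in this case, pointwise and with the $L^1_x$ rate $t^{-1/2+\delta_0}$, for small compactly supported perturbations and cutoff kernels of homogeneity $0\le\gamma<1$. Their paper is the starting point of ours.

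For viscous conservation laws, convergence to diffusion waves was proved by Chern and Liu \cite{CL}, Kawashima \cite{Ka87}, and Liu and Zeng \cite{LZ}. Higher-order terms were found by Koike \cite{Ko}. All the nonlinear results above assume that the perturbation is small in an $L^1$-type norm. For the scalar Burgers equation no such condition is needed, by Hopf's formula \cite{Ho}. For large perturbations in fluid models we mention \cite{LiLiang} and the recent preprint \cite{LiLiu} on viscous contact waves.

Much less is known for large solutions of BE. The renormalized solutions of \cite{DL} are not known to be bounded. The convergence rates of \cite{DV} are conditional and concern bounded domains. The large-amplitude solutions of \cite{DHWY} have small entropy. In one dimension one has the interaction estimates of Tartar \cite{Ta} and Bony \cite{Bo}, which Cercignani \cite{Ce} combined with the entropy dissipation. They gave global strong solutions for kernels truncated at small relative velocity \cite{BCP,Wy}. Very recently Zhu \cite{Zhu} showed, for true hard spheres in one dimension, that pointwise bounds propagate on every finite time interval without any smallness.

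It is thus natural to ask whether the fluid picture of \cite{LY,CWW} describes all solutions, or only the small ones. We show that for localized hard-sphere data it describes all of them.

\subsection{Main results}
We assume that $F_0$ is even in $\xi^2$ and $\xi^3$, and that
\begin{equation}\label{data}
F_0\ge0,\qquad \sup_{x,\xi}\ \jb x^3\jb\xi^k|F_0-\M|<\infty,\qquad k\ge k_0 ,
\end{equation}
where $k_0$ is an absolute constant fixed in Section \ref{sec:pre}. The supremum may be arbitrarily large. The conserved masses of the perturbation are
\[
m_j=\iint(F_0-\M)\,\M^{-1/2}E_j\,d\xi\,dx,\qquad j=1,2,3 .
\]
Put $c_j=B_j^{jj}/A_j$ and $\mu_j=(e^{c_jm_j}-1)/c_j$, with $\mu_j=m_j$ if $c_j=0$. The $j$-th diffusion wave is
\begin{equation}\label{theta}
\theta_j(t,x)=\frac{\mu_jH_j(1+t,x)}{1+c_j\mu_j\int_{-\infty}^xH_j(1+t,y)\,dy}.
\end{equation}
It solves $\cL_j\theta_j=B_j^{jj}\pa_x(\theta_j^2)$ and has integral $m_j$.

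\begin{theorem}[Large-time behavior of large solutions]\label{thm1}
Assume \eqref{data}. Then \eqref{BE} has a unique global solution $F\ge0$ such that $\|F(t)\|_{\infty,k}$ is bounded. For $t\ge0$ and $1\le p\le\infty$,
\begin{align}
\|F(t)-\M\|_{p,k-4}&\le C(1+t)^{-\frac12(1-\frac1p)},\label{main1}\\
\Big\|F(t)-\M-\M^{1/2}\sum_{j=1}^3\theta_j(t)E_j\Big\|_{1,k-4}&\le C(1+t)^{-\frac14}\log^3(2+t).\label{main2}
\end{align}
If $(m_1,m_2,m_3)\ne0$, then \eqref{main1} also holds in the reverse direction for large $t$, with another constant.
\end{theorem}

For the comparison with NS we recall the following result \cite{Ka83,Ka87}. There is $\eps_*>0$ such that, if $\|\omega(0)\|_{H^4}\le\eps_*$, then \eqref{NS} has a unique global solution, and
\begin{equation}\label{NSenergy}
\|\omega(t)\|_{H^4}^2+\int_t^\infty\|\pa_x\omega\|_{H^3}^2\,d\tau\le C\|\omega(s)\|_{H^4}^2\qquad(0\le s\le t).
\end{equation}
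This condition does not restrict the mass. Indeed, if $\varphi$ is a Schwartz function with integral one, then $\omega(0,x)=R^{-1}\varphi(x/R)\,m$ has integral $m$ and is small in $H^4$ for large $R$.

\begin{theorem}[Time-asymptotic fluid approximation]\label{thm2}
Let $F$ be as in Theorem \ref{thm1}. Let $\omega$ be any solution of \eqref{NS} with Schwartz initial datum such that $\|\omega(0)\|_{H^4}\le\eps_*$ and $\int\omega_j(0,x)\,dx=m_j$ for $j=1,2,3$. Then, for every $\delta_0>0$,
\begin{equation}\label{main3}
\|F(t)-\M_{\omega(t)}\|_{1,k-4}\le C_{\delta_0}(1+t)^{-\frac12+\delta_0}.
\end{equation}
\end{theorem}

The rate in \eqref{main3} is the one obtained in \cite{CWW} for small data. Only the three masses have to be matched. In particular, any two Boltzmann solutions with the same masses approach each other at this rate, however different their data are.

We state the limits of these results. The constants depend on $F_0$, and we do not track this dependence. We prove norm estimates, and not the pointwise estimates of \cite{CWW}. The kernels with $\gamma<1$ are not covered, because Lemma \ref{lem:coll} compares the collision rate with the rate at which particles cross, and for $\gamma<1$ this fails at small relative velocity.

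\subsection{Key ingredients and ideas of the proof}
The first stage shows that the amplitude of $F-\M$ tends to zero, with no rate. Here we follow the strategy of Zhu \cite{Zhu}: a pointwise comparison of gain and loss is combined with interaction estimates in the tradition of \cite{Ta,Bo,Ce}. The propagation of bounds on finite intervals is due to \cite{Zhu}. We give a complete proof because we need it on the line, over a Maxwellian background, and uniformly in time.

Small amplitude does not put us in the perturbative regime. The $L^2$ norm is only known to be bounded, and the $L^1$ norm is not controlled at all. Even for the expected profile \eqref{theta}, the term $\pa_x(u^2)$ has the same size as $\pa_x^2u$, multiplied by the mass. Hence the Duhamel estimates used for small data do not close.

The second stage, which is the core of the paper, deals with this difficulty. Let $u_i$ be the fluid variables and $U_i=\int_{-\infty}^xu_i$. Then $U_i$ solves a viscous Hamilton--Jacobi equation whose source is quadratic in all three families. A source $u_j^2$ with $j\neq i$ crosses the $i$-th characteristics. It can therefore be absorbed by adding a multiple of $\int_{-\infty}^xu_j^2$ to $U_i$, and this correction is bounded by the energy. Weights of a similar kind appear in \cite{Go,Al}. The remaining source $u_i^2$ is absorbed by passing to a large exponential of the corrected function. The outcome is
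\[
\sup_{t\ge0}\|U_i(t)\|_\infty<\infty .
\]
This estimate is invariant under the diffusive scaling and needs no smallness. It shows that the Hopf--Cole transformation $U_i\mapsto e^{c_iU_i}$ is bi-Lipschitz uniformly in time. That transformation removes the self-interaction exactly, and a weighted energy estimate then gives the optimal decay.

The third stage compares two solutions. Interactions between different families are treated by the cancellation of Liu and Zeng \cite[Lemma 3.4]{LZ}, which is also central in \cite{CWW}. It improves an $L^1$ rate $t^{-b}$ to $t^{-1/(4-4b)}$, up to logarithms. We iterate this gain, in the spirit of \cite{Ko}, so large constants do no harm.

\subsection{Organization of the paper}
Section \ref{sec:pre} contains the collision estimates and the linear theory. Section \ref{sec:large} proves that the amplitude tends to zero. Section \ref{sec:waves} develops the theory of diffusion waves of arbitrary mass for a class of macroscopic systems. Section \ref{sec:fluid} shows that BE and NS both belong to this class, and proves the two theorems. The estimates of the gain term are proved in the Appendix.

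\section{Preliminaries}\label{sec:pre}

\subsection{Basic properties of $Q$ and local solutions}
The factor $1/k$ in the next lemma goes back to Arkeryd \cite{Ar}; see also \cite{GMM}.

\begin{lemma}\label{lem:gain}
There is an absolute constant $C_0$ such that the following holds whenever $k\ge10$ and $0\le F(\xi)\le Kw_k$.
\begin{enumerate}
\item[(i)] $Q^+(F,F)\le\big(\frac{C_0}k\nu_F+C_kK\big)Kw_k$.
\item[(ii)] Let $a\ge0$, $W=\jb\xi^{4-k}(a+\jb\xi)^{-3}$ and $0\le g\le W$. Then
\[
Q^+(g,F)\le\Big(\frac{C_0}k\nu_F+C_kK\Big)W,\qquad \nu_gF\le C_kKW .
\]
If also $g\le Kw_k$, then $Q^+(g,g)\le C_kKW$.
\item[(iii)] For all $\eps>0$ and $N>0$,
\[
\frac{Q^+(F,F)}{w_k}\le\Big[\Big(\frac{C_0}k+\eps\Big)K+C_{k,\eps}N\Big]\nu_F
+C_{k,\eps}K\int|\xi^1-\xi_*^1|\,(F-Nw_k)_+(\xi_*)\,d\xi_* .
\]
\end{enumerate}
\end{lemma}

We fix $k_0\ge20$ such that $C_0/(k_0-4)\le1/20$. Define
\[
\mathcal H(t)=\iint\Big(F\log\frac F\M-F+\M\Big)d\xi\,dx,\qquad
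\cD(t,x)=\int|(\xi-\xi_*)\cdot\Omega|\Big(\sqrt{F'F_*'}-\sqrt{FF_*}\Big)^2d\Omega\,d\xi_*d\xi .
\]

\begin{lemma}[Local solutions]\label{lem:local}
Assume \eqref{data}. Then \eqref{BE} has a unique maximal solution $F\ge0$ with $\|F\|_{\infty,k}$ locally bounded in time. It can be continued as long as this norm stays bounded. On each compact interval of existence, $h=F-\M$ satisfies $|h|\le C\jb x^{-3}w_{k-4}$, the masses $m_j$ are conserved, and
\begin{equation}\label{H}
\mathcal H(t)+\int_0^t\!\!\int\cD\,dx\,ds\le\mathcal H(0)<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Use the iteration $(\pa_t+\xi^1\pa_x+\nu_{F^n})F^{n+1}=Q^+(F^n,F^n)$. Along a characteristic, $\int\nu_{F^n}e^{-\int\nu_{F^n}}\le1$. So Lemma \ref{lem:gain}(i) gives
\[
K_{n+1}\le\|F_0\|_{\infty,k}+\tfrac1{20}K_n+CTK_n^2,\qquad K_n=\sup_{t\le T}\|F^n\|_{\infty,k}.
\]
Hence $K_n$ is bounded for a time $T$ depending only on $\|F_0\|_{\infty,k}$. The difference $d^n=F^n-F^{n-1}$ satisfies
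\[
(\pa_t+\xi^1\pa_x+\nu_{F^n})d^{n+1}=2Q^+(d^n,F^n)-Q^+(d^n,d^n)-\nu_{d^n}F^n .
\]
By (ii) with $a=0$, the iteration is a contraction in $\|\cdot\|_{\infty,k-1}$ for small $T$. The same estimate gives uniqueness.

Next,
\begin{equation}\label{eqh}
(\pa_t+\xi^1\pa_x+\nu_F)h=2Q^+(h,F)-Q^+(h,h)-\nu_h\M=Q^+(h,F+\M)-\nu_h\M .
\end{equation}
Apply (ii) with $a=\min(\jb x,n)$, and note that $|\xi^1\pa_x\log W|\le3$. This bounds $h/W$ on compact time intervals, uniformly in $n$. Thus $|h|\le C\jb x^{-3}w_{k-4}$, and the conservation laws follow.

Finally, \eqref{H} is the $H$-theorem. To justify it, test the equation with $\log(F/\M+\eps)$ and write $Q(F,F)=Q(F+\eps\M,F+\eps\M)-2\eps Q(\M,h)$. The last term contributes $O(\eps|\log\eps|)$. Then let $\eps\to0$ and use Fatou's lemma.
\end{proof}

\subsection{Review of the linearized Boltzmann equation}
Let $\nu=\nu_\M\approx\jb\xi$, and let $\mathbb G^t$ be the solution operator of $\pa_tg+\xi^1\pa_xg=Lg$. We use the following classical facts; see \cite{EP,Uk,LY} and the summary in \cite[Section 2]{CWW}. The number $\delta>0$ is small and fixed, and $\chi$ is a smooth even cutoff, equal to $1$ on $[-\delta/2,\delta/2]$ and supported in $[-\delta,\delta]$.

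\begin{enumerate}
\item[(L1)] $L=-\nu+K$, with $|Kf|_4\lesssim|f|_3$. Also $|\nu^{-1}\Gamma(f,g)|_3\lesssim|f|_3|g|_3$ and $\mathbb P_0\Gamma=0$.
\item[(L2)] For $|\eta|\le2\delta$, the operator $L-i\eta\xi^1$ has three eigenvalues $\sigma_j(\eta)$ near zero. They are smooth in $\eta$, and
\begin{equation}\label{sigma}
\sigma_j(\eta)=-i\la_j\eta-A_j\eta^2+O(\eta^3),\qquad \operatorname{Re}\sigma_j(\eta)\le-\tfrac12A_j\eta^2,\qquad\sigma_j(-\eta)=\overline{\sigma_j(\eta)} .
\end{equation}
The eigenfunctions $e_j(\eta)$ are smooth in $\eta$ for the norm $|\cdot|_3$. They satisfy $\int e_ie_j\,d\xi=\delta_{ij}$, $e_j(-\eta)=\overline{e_j(\eta)}$, $e_j(0)=E_j$ and $\mathbb P_1e_j'(0)=iL^{-1}\mathbb P_1\xi^1E_j$.
\item[(L3)] Put $\ell_j(\eta)g=\chi(\eta)\int g\,e_j(\eta)\,d\xi$ and $\cP=\sum_je_j(D)\ell_j(D)$. Then $\cP$ commutes with $\mathbb G^t$, and the norm of $\mathbb G^t(1-\cP)$ on $L^2_{x,\xi}$ is at most $Ce^{-ct}$.
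\item[(L4)] The $L^2$--$L^\infty$ estimate, obtained by iterating Duhamel's formula as in \cite{Guo}:
\[
\|\mathbb G^tg\|_{\infty,3}\lesssim e^{-ct}\|g\|_{\infty,3}+\sup_{s\le t}e^{-c(t-s)}\|\mathbb G^sg\|_{L^2_{x,\xi}} .
\]
\end{enumerate}

We need a localized form of (L3). Define
\[
g^*(t,x)=\sup_{(t-1)_+\le s\le t,\ |y-x|\le1}|g(s,y)|_3,\qquad
\mathcal Ta(t)=\sum_{0\le n\le t}e^{-cn}\,\jb x^{-4}*a(t-n).
\]
For functions independent of $\xi$, the absolute value replaces $|\cdot|_3$. A composition of two such operators $\mathcal T$ is bounded by a third, with a smaller $c$.

\begin{lemma}\label{lem:nonfluid}
Let $\pa_tg+\xi^1\pa_xg-Lg=\nu S$ and $|g(0,x)|_3\le C_1\jb x^{-3}$. Then
\[
\big((1-\cP)g\big)^*\le C\,\mathcal TS^*+CC_1e^{-ct}\jb x^{-3},
\]
where $c$ and $C$ do not depend on $g$.
\end{lemma}

\begin{proof}
Let $g_0$ be supported in $|x|\le1$, with $\|g_0\|_{\infty,3}\le1$. By (L3) and (L4), $\|\mathbb G^t(1-\cP)g_0\|_{\infty,3}\lesssim e^{-ct}$. Since $c|\xi^1|\le\nu/2$ for small $c$, conjugation with $e^{\pm cx}$ gives $|\mathbb G^tg_0|_3\lesssim e^{Ct-c|x|}$. The symbol of $\mathbb G^t\cP$ is smooth and compactly supported, so $|\mathbb G^t\cP g_0|_3\lesssim(1+t)^8\jb x^{-8}$. Combining these bounds,
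\[
|\mathbb G^t(1-\cP)g_0(x)|_3\lesssim e^{-ct}\jb x^{-4}.
\]
Now let $g^0$ solve $(\pa_t+\xi^1\pa_x+\nu)g^0=\nu S$ with zero data. Because $\nu\gtrsim1+|\xi^1|$,
\[
|g^0(t,x)|_3\lesssim\sup_{s\le t,\,y}e^{-c(t-s+|x-y|)}|S(s,y)|_3,
\]
and so $(g^0)^*\lesssim\mathcal TS^*$. It remains to apply $1-\cP$ to $g=\mathbb G^tg(0)+g^0+\int_0^t\mathbb G^{t-s}Kg^0(s)\,ds$, and to cut $g(0)$ and $Kg^0$ into pieces of unit length.
\end{proof}

\section{Large solutions of the 1D Boltzmann equation}\label{sec:large}

The goal of this section is the following qualitative statement.

\begin{proposition}\label{prop:large}
Assume \eqref{data}. Then $F$ is global, $\sup_t\|F(t)\|_{\infty,k}<\infty$, and $\|F(t)-\M\|_{\infty,k-4}\to0$ as $t\to\infty$.
\end{proposition}

Throughout, $I=[t_0,t_0+T]$ is a compact interval of existence, and $d=\int_I\int\cD\,dx\,dt\le\mathcal H(0)$. In Subsections \ref{ss:int} and \ref{ss:bound}, constants depend only on $k$ and $\mathcal H(0)$.

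\subsection{Interaction estimates}\label{ss:int}
Suppose that $|\pa_tg+\xi^1\pa_xg|\le S$ on $I$, and put
\[
\bar g(y,\xi)=|g(t_0,y,\xi)|+\int_IS(t,y+\xi^1(t-t_0),\xi)\,dt .
\]
Then $|g(t,x,\xi)|\le\bar g(x-\xi^1(t-t_0),\xi)$. Changing variables from $t$ to $y$, we obtain for every line $x(t)=x_0+vt$
\begin{equation}\label{cross1}
\int_I\int|v-\xi^1|\,|g(t,x(t),\xi)|\,d\xi\,dt\le\iint_{\mathcal C}\bar g\,dy\,d\xi .
\end{equation}
Here $\mathcal C$ is the set of $(y,\xi)$ whose free trajectory meets the line during $I$. In the same way,
\begin{equation}\label{cross2}
\int_I\int\!\!\iint|\xi^1-\xi_*^1|\,|g(t,x,\xi)g(t,x,\xi_*)|\,d\xi\,d\xi_*dx\,dt\le\|\bar g\|_{L^1_{y,\xi}}^2 .
\end{equation}

The entropy dissipation enters in two ways. First, $|a^2-b^2|\le(a-b)^2+2b|a-b|$ for $a,b\geq0$. Hence, for any $E\subset I\times\R\times\R^3$,
\begin{equation}\label{QD}
\int_E|Q(F,F)|\le d+2\Big(d\int_E\nu_FF\Big)^{1/2}.
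\end{equation}
Second, the direction of $\xi'-\xi_*'$ is uniformly distributed for the measure $|(\xi-\xi_*)\cdot\Omega|\,d\Omega$. So half of this measure is carried by the set where $|\xi'^1-\xi_*'^1|\ge\frac12|\xi-\xi_*|$. On that set use $FF_*\le2F'F_*'+2(\sqrt{F'F_*'}-\sqrt{FF_*})^2$, and then exchange primed and unprimed variables. This gives
\begin{equation}\label{cD}
\int\nu_FF\,d\xi\le16\pi\iint|\xi^1-\xi_*^1|FF_*\,d\xi\,d\xi_*+4\cD .
\end{equation}

Fix $N_0\ge2$ such that $N_0w_k\ge e^{2+|\xi|^2/4}\M$. By \eqref{H}, for $N\ge N_0$ and all $t$,
\begin{equation}\label{high}
\iint_{\{F>Nw_k\}}\big(\jb\xi^2+\log N\big)F\,d\xi\,dx\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:coll}
Let $x(t)=x_0+\xi^1t$.
\begin{enumerate}
\item[(i)] $\int_I\nu_F(t,x(t),\xi)\,dt\ge cT-C$.
\item[(ii)] There is $d_0>0$ such that, if $d\le d_0$ and $N\ge N_0$, then
\[
\int_I\int|\xi^1-\xi_*^1|\,(F-Nw_k)_+(t,x(t),\xi_*)\,d\xi_*dt\lesssim\frac1{\log N}+\sqrt{d(1+T)} .
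\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=(F-N_0w_k)_+$ and $g(t,x)=\int\jb\xi G\,d\xi$. Then $\nu_F\lesssim\jb\xi(1+g)$, and $\int g\,dx\lesssim1$ by \eqref{high}.

(i) At each time, the set $E=\{|\xi|\le1,\ F<\M/2\}$ has measure $\lesssim1$, by \eqref{H}. On this set $\nu_FF\lesssim1+g$. So \eqref{QD} gives $\int_E|Q(F,F)|\lesssim1+\sqrt T$. Apply \eqref{cross1} to $\underline G=\mathbf 1_{|\xi|\le1}(\M/2-F)_+$, with $S=\mathbf 1_E|Q(F,F)|$. Since
\[
\nu_F\ge2\pi\int_{|\xi_*|\le1}|\xi^1-\xi_*^1|\big(\tfrac12\M-\underline G\big)(\xi_*)\,d\xi_*,
\]
we obtain $\int_I\nu_F\,dt\ge cT-C(1+\sqrt T)$. This implies (i).

(ii) Now let $E=\{F>N_0w_k\}$, and put $X=\int_E|Q(F,F)|$ and $Z=\int_E\nu_FF$. Both are finite by \eqref{high}. The points $(t,x)$ with $g\le1$ contribute $\lesssim T$ to $Z$. At the points with $g>1$, \eqref{cD} gives
\[
\int\nu_FF\,d\xi\lesssim g+\iint|\xi^1-\xi_*^1|GG_*\,d\xi\,d\xi_*+\cD .
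\]
Applying \eqref{cross2} to $G$, and then \eqref{QD}, we find
\[
Z\lesssim T+d+(1+X)^2\lesssim1+T+dZ .
\]
If $d\le d_0$, then $Z\lesssim1+T$, and hence $X\lesssim\sqrt{d(1+T)}$. Finally apply \eqref{cross1} to $(F-Nw_k)_+$, whose $L^1$ norm is $\lesssim1/\log N$ by \eqref{high}.
\end{proof}

\subsection{The uniform bound}\label{ss:bound}
Let $K=\sup_I\|F\|_{\infty,k}$ and $d\le d_0$. Integrate \eqref{BE} along characteristics, with the damping $\nu_F$. By Lemma \ref{lem:gain}(iii) with $\eps=1/20$ and by Lemma \ref{lem:coll}, for $t\in I$,
\[
\|F(t)\|_{\infty,k}\le\min\big(1,Ce^{-c(t-t_0)}\big)\|F(t_0)\|_{\infty,k}+\tfrac1{10}K+CN+CK\Big(\frac1{\log N}+\sqrt{d(1+T)}\Big).
\]
Fix $N$ large. If $d(1+T)$ is small enough, the terms containing $K$ add up to at most $K/4$. Therefore
\begin{equation}\label{Kbound}
K\le\tfrac43\|F(t_0)\|_{\infty,k}+C,\qquad
\|F(t_0+T)\|_{\infty,k}\le\big(Ce^{-cT}+\tfrac13\big)\|F(t_0)\|_{\infty,k}+C .
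\end{equation}
Suppose that the maximal time of existence is finite. Then $d(1+T)$ is small on all intervals close to it, so the first inequality contradicts Lemma \ref{lem:local}. Thus $F$ is global.

Next fix $T$ with $Ce^{-cT}\le1/6$. By \eqref{H}, $d\to0$ as $t_0\to\infty$. So \eqref{Kbound} can be iterated from some time on, and $\sup_t\|F(t)\|_{\infty,k}<\infty$.

\subsection{Decay of the amplitude}
Let $h=F-\M$. Since $F$ is bounded, \eqref{H} gives $\sup_t\|h(t)\|_{L^2_{x,\xi}}<\infty$. By \eqref{QD}, the $L^1$ norm of $Q(F,F)$ over $I\times[x-R,x+R]\times\R^3$ tends to zero as $t_0\to\infty$, for fixed $T$ and $R$, uniformly in $x$. We write $o(1)$ for such quantities.

Fix $R$ and $\eps>0$, and let $|\xi|\le R$. By the Carleman formula \eqref{carleman}, the right side of \eqref{eqh} is bounded by
\[
C\int\big(|\xi-\xi_*|^{-1}+1+|\xi-\xi_*|\big)|h(\xi_*)|\,d\xi_*\le\eps+C_\eps\int_{|\xi_*|\le R_\eps}|\xi^1-\xi_*^1|\,|h(\xi_*)|\,d\xi_* .
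\]
Here we used $|h|\lesssim w_k$ to discard large $\xi_*$ and a thin slab around $\xi_*^1=\xi^1$. Along a characteristic, write $h^\sharp(t)$ for $h$, and $q(t)$ for the last integral. By Lemma \ref{lem:coll}(i),
\begin{equation}\label{hsharp}
|h^\sharp(t)|\le Ce^{-c(t-t_0)}+C\eps+C_\eps\int_{t_0}^te^{-c(t-s)}q(s)\,ds .
\end{equation}
By \eqref{cross1},
\begin{equation}\label{qflux}
\int_Iq\,dt\le\|h(t_0)\|_{L^1(\mathcal B)}+o(1),
\end{equation}
where $\mathcal B$ is the product of an interval of length $C_\eps T$ and the ball $\{|\xi_*|\le R_\eps\}$. By the Cauchy--Schwarz inequality, the right side is at most $C_\eps\sqrt T+o(1)$. Averaging \eqref{hsharp} over $I$, we get
\[
|h^\sharp(t_0+T)|\le\frac1T\int_I|h^\sharp|\,dt+\int_I|Q(F,F)^\sharp|\,dt
\le\frac CT+C\eps+\frac{C_\eps}{\sqrt T}+o(1)+\int_I|Q(F,F)^\sharp|\,dt .
\]
Integrate over a unit interval in $x$ and over $|\xi|\le R$. Let $t_0\to\infty$, then $T\to\infty$, then $\eps\to0$. It follows that, for every $R$,
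\[
\sup_x\int_x^{x+1}\!\!\int_{|\xi|\le R}|h(t)|\,d\xi\,dy\to0\qquad(t\to\infty).
\]
Now the right side of \eqref{qflux} is $o(1)$. So \eqref{hsharp} gives
\[
\limsup_{t\to\infty}\ \sup_{x,\ |\xi|\le R}|h(t,x,\xi)|\le Ce^{-cT}+C\eps
\]
for all $T$ and $\eps$, and this limit is zero. Since $|h|\lesssim w_k$, Proposition \ref{prop:large} follows. \qed

\section{Diffusion waves of arbitrary mass}\label{sec:waves}

This section is independent of the kinetic equation. We first describe the class of systems to which BE and NS will be reduced. In the definition, $\rho$ is a majorant for all quantities of the size of $\pa_xu$.

\begin{definition}\label{def:adm}
Let $u:[0,\infty)\times\R\to\R^3$ be locally Lipschitz in time with values in $L^2$. Assume that its Fourier transform in $x$ is supported in $[-\delta,\delta]$, and that its values lie in a small fixed ball on which $\cN$ is smooth. Assume also that $|u(0,x)|\lesssim\jb x^{-3}$ and $\int u(0,x)\,dx=m$. We call $u$ an \emph{admissible flow with mass $m$} if there are functions $\rho(t,x)\ge0$ and $Y(t)\ge0$ with the following properties.
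\begin{enumerate}
\item[(A1)] For some smooth symbols $\sigma_j$ on $[-2\delta,2\delta]$ satisfying \eqref{sigma},
\[
\pa_tu_j=\sigma_j(D)u_j+\pa_x\big(\cN_j(u)+\cR_j\big),\qquad |\cR|\lesssim(|u|+\rho)\rho,\qquad \jb x^{-4}*|\pa_xu|\lesssim\rho .
\]
\item[(A2)] $\|u(t)\|_\infty+\|\rho(t)\|_\infty$ is bounded and tends to zero as $t\to\infty$.
\item[(A3)] $\|\rho(t)\|_2^2\lesssim Y(t)$, and for $0\le s\le t$,
\[
\|u(t)\|_2^2+Y(t)+\int_t^\infty Y\,d\tau\lesssim\|u(s)\|_2^2+Y(s)<\infty .
\]
\end{enumerate}
\end{definition}

No smallness of $m$, $\|u\|_1$ or $\|u\|_2$ is assumed.

\begin{theorem}\label{thm:waves}
Let $u$ be an admissible flow with mass $m$, and let $\theta$ be given by \eqref{theta}. Then for $t\ge2$ and $1\le p\le\infty$,
\begin{gather}
\|u\|_p\lesssim t^{-\frac12(1-\frac1p)},\qquad Y\lesssim t^{-\frac12},\qquad\|\pa_xu\|_1+\|\pa_tu\|_1\lesssim t^{-\frac12}\log t,\label{decay}\\
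\|u-\theta\|_1\lesssim t^{-\frac14}\log^3t .\label{utheta}
\end{gather}
If $\tilde u$ is another admissible flow with the same mass, possibly with other symbols $\sigma_j$, then $\|u-\tilde u\|_1\lesssim t^{-1/2+\delta_0}$ for every $\delta_0>0$.
\end{theorem}

We begin with some consequences of the definition. By \eqref{sigma}, the equation can be written as
\begin{equation}\label{equ}
\pa_tu_j+\la_j\pa_xu_j=\pa_x\phi_j,\qquad \phi_j=A_j\pa_xu_j+\pa_xr_j+\cN_j(u)+\cR_j,
\end{equation}
where $r_j$ is the convolution of $\pa_xu_j$ with a Schwartz function. Since $u$ has bounded frequencies, $|\pa_xu|+|r|+|\pa_xr|\lesssim\rho$. Hence $|\phi_j|\lesssim|u|^2+\rho$.

Let $K_j(t)$ be the kernel of $e^{t\sigma_j(D)}$, multiplied by a cutoff equal to one on $[-\delta,\delta]$. By \eqref{sigma} and the inequality $\|K\|_1^2\lesssim\|K\|_2\|(x-\la_jt)K\|_2$,
\begin{equation}\label{kernel}
\|\pa_x^nK_j(t)\|_p\lesssim(1+t)^{-\frac n2-\frac12(1-\frac1p)} .
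\end{equation}
Duhamel's formula reads
\begin{equation}\label{duhamel}
u_j(t)=K_j(t)*u_j(0)+\int_0^t\pa_xK_j(t-s)*(\cN_j(u)+\cR_j)(s)\,ds .
\end{equation}
So $u$ is bounded in $L^1$ on bounded time intervals. Set $U_j=\int_{-\infty}^xu_j$. On such intervals $U_j-m_j\mathbf 1_{x>0}$ is bounded in $L^1\cap L^\infty$, and
\begin{equation}\label{eqU}
\cL_jU_j=\cN_j(u)+\cR_j+\pa_xr_j .
\end{equation}
Finally, averaging (A3) over $s\in[t/2,t]$ gives
\begin{equation}\label{avg}
\|u(t)\|_2^2+Y(t)+\int_t^\infty Y\,d\tau\lesssim\frac1t\int_{t/2}^t\|u\|_2^2\,ds+\frac1t .
\end{equation}

\subsection{Transversal interactions}
The first lemma says that the energy of each family is conserved up to an integrable error.

\begin{lemma}\label{lem:W}
Let $W_i=\sum_{j\ne i}\operatorname{sgn}(\la_i-\la_j)\int_{-\infty}^xu_j^2\,dy$. There is a nonnegative $\gamma\in L^1(0,\infty)$ such that
\begin{equation}\label{eqW}
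(\pa_t+\la_i\pa_x)W_i\ge c\sum_{j\ne i}u_j^2-C\big(|u|^3+|u|\rho\big)-\gamma(t).
\end{equation}
Moreover $|W_i|\le\|u\|_2^2$, $|\pa_xW_i|\le|u|^2$ and $|\pa_x^2W_i|\lesssim|u|\rho$.
\end{lemma}

\begin{proof}
Let $Z=\sum_{j\ne l}|u_ju_l|$. By \eqref{equ},
\[
(\pa_t+\la_j\pa_x)u_j^2=2\pa_x(u_j\phi_j)-2\cN_j(u)\,\pa_xu_j+O(\rho^2).
\]
Write $\cN_j(u)=\sum_ln_{jl}(u_l)+O(Z)$, where $n_{jl}$ is the restriction of $\cN_j$ to the $l$-th axis. The term $n_{jj}(u_j)\pa_xu_j$ is the derivative of a function of size $|u_j|^3$. For $l\ne j$,
\[
n_{jl}(u_l)\pa_xu_j=\pa_x\big(u_jn_{jl}(u_l)\big)+O(\rho Z).
\]
Therefore
\begin{equation}\label{energyj}
\pa_tu_j^2+\pa_x(\la_ju_j^2+q_j)=s_j,\qquad|q_j|\lesssim|u_j|(|u|^2+\rho),\qquad|s_j|\lesssim\rho^2+\rho Z .
\end{equation}
If $\la_j>\la_l$, this gives
\[
\frac d{dt}\iint_{x<y}u_j^2(x)u_l^2(y)\,dx\,dy+(\la_j-\la_l)\int u_j^2u_l^2\,dx
\lesssim\int Z\big(|u|^3+\rho\big)dx+\|u\|_2^2\int(\rho^2+\rho Z)\,dx .
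\]
Sum over the three pairs and use Young's inequality. We have $\|u\|_6^6\lesssim\|u\|_2^4\|\pa_xu\|_2^2\lesssim Y$, and $Y$ is integrable. Hence $Z\in L^2_{t,x}$, and so $s_j\in L^1_{t,x}$.

Integrating \eqref{energyj} over $(-\infty,x)$ now gives \eqref{eqW} with $\gamma=\sum_j\|s_j\|_1$. The other bounds are immediate.
\end{proof}

\subsection{The bound on the antiderivatives}

\begin{lemma}\label{lem:U}
$\sup_{t\ge0}\|U_i(t)\|_\infty<\infty$ for $i=1,2,3$.
\end{lemma}

\begin{proof}
Fix a sign and put
\[
V=\pm U_i-PW_i-P\int_0^t\gamma\,ds .
\]
The last two terms are bounded uniformly in time. So it suffices to bound $V$ from above. By \eqref{eqU} and Lemma \ref{lem:W},
\[
\cL_iV\le C|u|^2-cP\sum_{j\ne i}u_j^2+C_P\big(|u|^3+|u|\rho+\rho^2\big)\pm\pa_xr_i ,
\]
where $C$ does not depend on $P$. Fix $P$ so large that the second term dominates the transversal part of $|u|^2$. We have $\pa_xV=\pm u_i+O(|u|^2)$, and $\|u\|_\infty\to0$. Hence there is $t_1$ such that, for $t\ge t_1$,
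\[
\cL_iV\le C_1(\pa_xV)^2+C\rho^2\pm\pa_xr_i .
\]
Let $\kappa=(C_1+1)/A_i$ and $J=e^{\kappa V}$. Then
\begin{align*}
\cL_iJ&\le\kappa J\big(-(\pa_xV)^2+C\rho^2\big)\pm\kappa\pa_x(Jr_i)\mp\kappa^2Jr_i\,\pa_xV\\
&\le CJ\rho^2\pm\kappa\pa_x(Jr_i).
\end{align*}
Let $t_2\ge t_1$ and $\bar J=\sup_{t_2\le s\le t}\|J(s)\|_\infty$, which is finite. By Duhamel's formula,
\[
\bar J\le\|J(t_2)\|_\infty+C\bar J\sup_{\tau\ge t_2}\int_{t_2}^\tau\big\|H_i(\tau-s)*\rho^2(s)+|\pa_xH_i(\tau-s)|*\rho(s)\big\|_\infty\,ds .
\]
For $\tau-s\le1$ we estimate $\rho$ in $L^\infty$. For $\tau-s\ge1$ we use $\|H_i\|_\infty\lesssim1$ and $\|\pa_xH_i\|_2\lesssim(\tau-s)^{-3/4}$. The last bound is square integrable in time. So the supremum is at most
\[
C\sup_{s\ge t_2}\|\rho(s)\|_\infty+C\Big(\int_{t_2}^\infty Y\,ds\Big)^{1/2},
\]
which tends to zero as $t_2\to\infty$. For large $t_2$ we conclude that $\bar J\le2\|J(t_2)\|_\infty$, independently of $t$.
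\end{proof}

\subsection{Optimal decay}
We now make the Hopf--Cole transformation. Put
\[
\Omega_i=e^{c_iU_i},\qquad\Phi_i=(\Omega_i-1)/c_i,
\]
with $\Phi_i=U_i$ if $c_i=0$. By Lemma \ref{lem:U}, $\Omega_i$ is bounded above and below by positive constants. Since $A_ic_i=B_i^{ii}$, the self-interaction cancels in \eqref{eqU}:
\begin{equation}\label{eqPhi}
\cL_i\Phi_i=\sum_{(j,l)\ne(i,i)}B_i^{jl}\,\Omega_iu_ju_l+\mathcal Z_i+\pa_x(\Omega_ir_i),\qquad
|\mathcal Z_i|\lesssim|u|^3+|u|\rho+\rho^2 .
\end{equation}
The same transformation takes $\Theta_i=\int_{-\infty}^x\theta_i$ to $\bar\Phi_i=\mu_i\int_{-\infty}^xH_i(1+t)$, and $\cL_i\bar\Phi_i=0$. The difference $\Psi_i=\Phi_i-\bar\Phi_i$ is uniformly bounded, belongs to $L^2$, and solves \eqref{eqPhi}. Moreover,
\[
|U_i-\Theta_i|\lesssim|\Psi_i|,\qquad|u_i|\lesssim|\pa_x\Psi_i|+|\theta_i|,\qquad|\pa_x\Psi_i|\lesssim|u_i|+|\theta_i| .
\]

\smallskip\noindent\emph{Step 1: the energy tends to zero.}
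Multiplying \eqref{eqPhi} by $\Psi_i$ gives $\frac d{dt}\|\Psi_i\|_2^2\lesssim\|u\|_2^2+\|\rho\|_2^2\lesssim1$. So $\|U-\Theta\|_2^2\lesssim1+t$. For $t\geq1$ it follows that
\[
\|u-\theta\|_2^2\le\|U-\Theta\|_2\|\pa_x(u-\theta)\|_2\lesssim\sqrt{tY}+t^{-1/4}.
\]
The average of $\sqrt{sY(s)}$ over $[t/2,t]$ is $\lesssim(\int_{t/2}^tY)^{1/2}$, which tends to zero. By \eqref{avg}, $\|u(t)\|_2\to0$.

\smallskip\noindent\emph{Step 2: the $L^2$ rate.}
Let $\mathcal E=\sum_i\int e^{-PW_i}\Psi_i^2\,dx$, with a new large parameter $P$. By Step 1, for each $P$ the weights lie in $[1/2,2]$ when $t$ is large. For such $t$, \eqref{eqW} and \eqref{eqPhi} give
\begin{align*}
\mathcal E'+c\|\pa_x\Psi\|_2^2+cP\sum_{j\ne i}\int\Psi_i^2u_j^2\,dx
&\le C\sum_{j\ne i}\int|\Psi_i||u_j||u|\,dx+P\gamma\mathcal E\\
&\quad+C_P\int\Big(|u|^3+|\theta||u|^2+(|u|+|\theta|)\rho+\rho^2\Big)dx ,
\end{align*}
where the sums run over pairs $(i,j)$, and $c$ and $C$ do not depend on $P$. Here we used that every pair $(j,l)\ne(i,i)$ contains an index different from $i$.

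The first term on the right is at most the last term on the left plus $CP^{-1}\|u\|_2^2$. Also $\|u\|_2^2\lesssim\|\pa_x\Psi\|_2^2+t^{-1/2}$. Fix $P$ large, and then take $t$ so large that $C_P(\|u\|_\infty+\|\theta\|_\infty)$ is small. We obtain
\[
\mathcal E'+c\|u\|_2^2\le P\gamma\mathcal E+CY+Ct^{-1/2}.
\]
Both $\gamma$ and $Y$ are integrable. Gronwall's inequality gives $\int_0^t\|u\|_2^2\,ds\lesssim\sqrt t$ for $t\geq1$. By \eqref{avg},
\begin{equation}\label{L2}
\|u(t)\|_2^2+Y(t)+\int_t^\infty Y\,ds\lesssim(1+t)^{-1/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: the other norms.}
By \eqref{L2},
\[
\|\cN(u)\|_1\lesssim(1+t)^{-1/2},\qquad\|\cR\|_1\lesssim(1+t)^{-1/4}\sqrt Y\lesssim(1+t)^{-1/2}.
\]
So \eqref{kernel} and \eqref{duhamel} give, for $t\ge2$,
\[
\|u\|_1\lesssim1,\qquad\|u\|_4\lesssim t^{-3/8},\qquad\|\pa_xu\|_1\lesssim t^{-1/2}\log t .
\]
The bound on $\|\pa_tu\|_1$ follows from (A1), since $\cN(u)+\cR$ has bounded frequencies. Using \eqref{duhamel} once more, and the Cauchy--Schwarz inequality for the last term,
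\[
\|u(t)\|_\infty\lesssim t^{-\frac12}+\int_{t/2}^t\Big[(1+t-s)^{-\frac34}\|u\|_4^2+(1+t-s)^{-1}t^{-\frac14}\sqrt Y\Big]ds\lesssim t^{-\frac12}.
\]
This proves \eqref{decay}.

\subsection{Comparison of two flows}
We first collect some bounds on dyadic intervals. Let $T\ge2$. By \eqref{decay} and \eqref{L2},
\begin{equation}\label{dy1}
\int_T^{2T}\big(\|\mathcal Z\|_1+\|\cR\|_1+\|\pa_x\cN(u)\|_1\big)dt\lesssim1 .
\end{equation}
Differentiating \eqref{duhamel} twice gives
\[
\|\pa_x^2u(t)\|_1\lesssim t^{-1}+\int_{t/2}^t(1+t-s)^{-1}\big(\|\pa_x\cN(u)\|_1+\|\cR\|_1\big)ds .
\]
Integrate this in $t$ and use (A1). We get
\begin{equation}\label{dy2}
\int_T^{2T}\big(\|\pa_x^2u\|_1+\|(\pa_t+\la_j\pa_x)u_j\|_1\big)dt\lesssim\log T .
\end{equation}
Thus on $[T,2T]$ we have $|u_j(t,x)|\le\bar u_j(x-\la_jt)$ for some $\bar u_j$ with $\|\bar u_j\|_1\lesssim\log T$. Since the speeds are distinct,
\begin{equation}\label{dy3}
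\int_T^{2T}\|u_ju_l\|_1\,dt\lesssim\log^2T\qquad(j\ne l).
\end{equation}

Let $p_i=\pa_x\Phi_i=\Omega_iu_i$. For a fixed large $t$ and $0\le a\le b\le t$, put
\[
I_i^{jl}(a,b)=\int_a^b\pa_xH_i(t-s)*(\Omega_iu_ju_l)(s)\,ds .
\]

\begin{lemma}\label{lem:expansion}
For large $t$,
\begin{equation}\label{expansion}
\Big\|p_i(t)-\mu_iH_i(1+t)-\sum_{(j,l)\ne(i,i)}B_i^{jl}I_i^{jl}(0,t)\Big\|_1\lesssim t^{-1/2}\log^2t .
\end{equation}
Moreover, for $2\le\tau\le t/2$,
\begin{align}
\|I_i^{jl}(0,t-\tau)\|_1&\lesssim\tau^{-1/2}\log^3t\qquad(j\ne l),\label{Ijl}\\
\|I_i^{jj}(\tau,t)\|_1&\lesssim\tau^{-1/2}\log^2t\qquad(j\ne i).\label{Ijj}
\end{align}
\end{lemma}

\begin{proof}
Differentiate \eqref{eqPhi} in $x$ and use Duhamel's formula. Since $\Psi_i(0)\in L^1$, the initial term differs from $\mu_iH_i(1+t)$ by $O(t^{-1/2})$ in $L^1$.

Consider the term $\mathcal Z_i$. By \eqref{dy1}, the times $s\le t/2$ contribute $\lesssim t^{-1/2}\log t$. For $s\ge t/2$ we have $\|\mathcal Z\|_1\lesssim t^{-1}+t^{-1/4}\sqrt Y$. We use $Y\lesssim t^{-1/2}$ when $t-s\le1$, and the Cauchy--Schwarz inequality with \eqref{L2} otherwise. This gives
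\[
\int_{t/2}^t(t-s)^{-1/2}\|\mathcal Z\|_1\,ds\lesssim t^{-1/2}\sqrt{\log t}.
\]
For the last term in \eqref{eqPhi}, note that $\|\Omega_ir_i\|_{W^{1,1}}\lesssim\|\pa_xu\|_1$. Its contribution is therefore bounded by
\[
C\int_0^t\min\big((t-s)^{-1},(t-s)^{-1/2}\big)\|\pa_xu(s)\|_1\,ds\lesssim t^{-1/2}\log^2t .
\]
This proves \eqref{expansion}. The bound \eqref{Ijl} follows from \eqref{dy3} and $\|\pa_xH_i(t-s)\|_1\lesssim\tau^{-1/2}$.

For \eqref{Ijj}, let $g=\Omega_iu_j^2$ and $G=(\pa_t+\la_j\pa_x)g-A_i\pa_x^2g$. Then $(\la_i-\la_j)\pa_xg=\cL_ig-G$, and so
\[
(\la_i-\la_j)I_i^{jj}(\tau,t)=g(t)-H_i(t-\tau)*g(\tau)-\int_\tau^tH_i(t-s)*G(s)\,ds .
\]
The first two terms are $O(\tau^{-1/2})$ in $L^1$. Next, $(\pa_t+\la_j\pa_x)\Omega_i=c_i\Omega_i\big((\la_j-\la_i)u_i+\phi_i\big)$. Hence
\[
|G|\lesssim|u|\Big(|u_iu_j|+|(\pa_t+\la_j\pa_x)u_j|+|\pa_x^2u|+|u|^3+|u|\rho\Big)+\rho^2 .
\]
By \eqref{decay}, \eqref{L2}, \eqref{dy2} and \eqref{dy3}, we have $\int_T^{2T}\|G\|_1\,ds\lesssim T^{-1/2}\log^2T$. Summing over dyadic $T\ge\tau$ gives \eqref{Ijj}.
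\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:waves}]
Let $\tilde u$ be a second admissible flow with mass $m$, and mark its associated quantities with a tilde. We have $u_i=p_i/\Omega_i$ and $\Omega_i=1+c_i\int_{-\infty}^xp_i$. Therefore
\begin{equation}\label{HC}
\|u_i-\tilde u_i\|_1\lesssim\|p_i-\tilde p_i\|_1,\qquad\|\Omega_i-\tilde\Omega_i\|_\infty\lesssim\|u_i-\tilde u_i\|_1 .
\end{equation}
Suppose that $\|(u-\tilde u)(s)\|_1\lesssim(1+s)^{-b}$ for some $0\le b<1/2$. This is true for $b=0$. By \eqref{decay} and \eqref{HC},
\[
\|(\Omega_iu_ju_l-\tilde\Omega_i\tilde u_j\tilde u_l)(s)\|_1\lesssim(1+s)^{-\frac12-b}.
\]
We subtract the two expansions \eqref{expansion}. On the intervals covered by \eqref{Ijl} and \eqref{Ijj} we estimate each flow separately. On the remaining intervals we use the last bound.

For $j\ne l$, choose $\tau=t^{1/2+b}$. Then
\[
\|(I_i^{jl}-\tilde I_i^{jl})(0,t)\|_1\lesssim\tau^{-\frac12}\log^3t+\tau^{\frac12}t^{-\frac12-b}\lesssim t^{-\frac14-\frac b2}\log^3t .
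\]
For $j=l\ne i$, choose $\tau=t^{1/(2-2b)}$. Then
\[
\|(I_i^{jj}-\tilde I_i^{jj})(0,t)\|_1\lesssim\tau^{-\frac12}\log^2t+t^{-\frac12}\tau^{\frac12-b}\lesssim t^{-\frac1{4-4b}}\log^2t .
\]
Since $\frac14+\frac b2\ge\frac1{4-4b}$, we obtain from \eqref{HC}
\[
\|(u-\tilde u)(t)\|_1\lesssim t^{-\frac1{4-4b}}\log^3t .
\]
So the assumption holds again with any exponent $b'<1/(4-4b)$. The iterates of the map $b\mapsto1/(4-4b)$ starting from $0$ are $n/(2n+2)$, and they tend to $1/2$. Finitely many steps therefore give the rate $t^{-1/2+\delta_0}$.

Finally, the same two splittings with $b=0$, applied to $u$ alone, give $\|p_i-\mu_iH_i(1+t)\|_1\lesssim t^{-1/4}\log^3t$. The first inequality in \eqref{HC} also holds with $\theta$ in place of $\tilde u$. This proves \eqref{utheta}.
\end{proof}

\section{Fluid approximation to the Navier--Stokes equation}\label{sec:fluid}

We shall use the following remark several times. Let $a(\eta)$ be smooth and compactly supported. Then $a(D)-a(0)$ is the composition of $\pa_x$ with the convolution by a bounded, rapidly decreasing kernel.

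\subsection{Reduction of the Boltzmann equation}

\begin{proposition}\label{prop:BE}
Assume \eqref{data}. There are $t_0\ge0$ and an admissible flow $u$ with mass $m$ such that, for $1\le p\le\infty$,
\begin{equation}\label{FMu}
\|F(t_0+t)-\M_{u(t)}\|_{p,k-4}\lesssim\int_0^te^{-c(t-s)}\|\pa_xu(s)\|_p\,ds+e^{-ct}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: removal of the polynomial tail.}
We use a splitting of the type introduced by Caflisch \cite{Ca}; compare \cite{GMM,DuL}. Let $l=k-4$, $h=F-\M$ and $\cK h=2Q^+(\M,h)-\nu_h\M$. For a large $R$ put $\cK_0=\mathbf 1_{|\xi|\le R}\cK$ and $\cK_1=\cK-\cK_0$. By Lemma \ref{lem:gain}(ii), with exponent $l+1$ and $a=0$, and by (L1), we can fix $R$ so that
\[
|\nu^{-1}\cK_1h|_l\le\tfrac14|h|_l,\qquad|\nu^{-1}\mathbf 1_{|\xi|>R}Kf|_3\le\tfrac14|f|_3 .
\]
By Lemma \ref{lem:gain}(i), we also have $|\nu^{-1}Q(h,h')|_l\lesssim|h|_l|h'|_l$.

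Let $\eps$ be a small absolute constant. By Proposition \ref{prop:large}, we can move the time origin to a time $t_0$ after which $\|h\|_{\infty,l}\le\eps$. The problem
\[
(\pa_t+\xi^1\pa_x+\nu)f=\mathbf 1_{|\xi|>R}Kf+\Gamma(f,f)+\M^{-1/2}\cK_0h,\qquad f(0)=0,
\]
has a global solution with $\|f\|_{\infty,3}\lesssim\eps$, by the contraction principle. The function $h_1=h-\M^{1/2}f$ solves
\[
(\pa_t+\xi^1\pa_x+\nu)h_1=\cK_1h_1+Q\big(h_1,h+\M^{1/2}f\big),\qquad h_1(0)=h(0).
\]
In both equations, the terms on the right that contain the unknown are bounded by $\nu/2$ times its weighted norm. Since $\nu\gtrsim1+|\xi^1|$, the estimate along characteristics tolerates the weights $e^{ct}$ and $\jb{cx}^3$ for small $c$. With Lemma \ref{lem:local} and Proposition \ref{prop:large}, it gives
\[
|h_1(t,x)|_l\lesssim e^{-ct}\jb x^{-3},\qquad\|f(t)\|_{\infty,3}\to0 .
\]
It also gives $|f|_3\lesssim\jb x^{-3}$ on bounded time intervals. Below, $\mathsf e$ denotes any quantity bounded by $Ce^{-ct}\jb x^{-3}$. In this notation,
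\begin{equation}\label{eqf}
\pa_tf+\xi^1\pa_xf-Lf=\Gamma(f,f)+S,\qquad S=\M^{-1/2}\cK_0h_1,\qquad|S|_3=\mathsf e .
\end{equation}

\smallskip\noindent\emph{Step 2: the fluid variables.}
Let $a_j=\int h_1\M^{-1/2}E_j\,d\xi$, and define
\[
u_j=\ell_j(D)f+\chi(D)a_j .
\]
Then $|u(0,x)|\lesssim\jb x^{-3}$ and $\int u(0)\,dx=m$. Also $\|u\|_\infty\lesssim\eps$ and $\|u\|_\infty\to0$. Write $\ell_j(\eta)=\chi(\eta)\ell_j(0)+i\eta\,b_j(\eta)$. The conservation laws for $h$, together with \eqref{eqf}, give $\pa_ta_j=-\ell_j(0)S+\pa_x\mathsf e$. Since $\ell_j(0)\Gamma=0$, we obtain
\begin{equation}\label{equBE}
\pa_tu_j=\sigma_j(D)u_j+\pa_x\big(b_j(D)\Gamma(f,f)+\mathsf e\big).
\end{equation}

Let $\sm=\sm(u)$ and $g=f-\sm$. Since $\M_u$ is a Maxwellian, $L\sm+\Gamma(\sm,\sm)=0$. By (L2),
\[
b_j(0)\Gamma(\sm,\sm)=-\langle L\sm,L^{-1}\mathbb P_1\xi^1E_j\rangle_\xi=-\langle\xi^1\mathbb P_1\sm,E_j\rangle_\xi=\cN_j(u).
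\]
So \eqref{equBE} is the equation in (A1), with
\begin{equation}\label{RBE}
\cR_j=\big(b_j(D)-b_j(0)\big)\Gamma(\sm,\sm)+b_j(D)\Gamma(g,2\sm+g)+\mathsf e .
\end{equation}

\smallskip\noindent\emph{Step 3: the deviation from the local Maxwellian.}
The function $g$ solves
\[
\pa_tg+\xi^1\pa_xg-Lg=\Gamma(g,f+\sm)-\sm'(u)(\pa_tu+\xi^1\pa_xu)+S .
\]
Its fluid part is determined by $\ell_j(D)g=-(\ell_j(D)-\ell_j(0))\sm-\chi(D)a_j$. By Lemma \ref{lem:nonfluid} and the remark at the start of this section,
\[
g^*\lesssim\mathcal T\big(\eps g^*+(\pa_xu)^*+(\pa_tu)^*\big)+\mathsf e .
\]
By \eqref{equBE}, $|\pa_tu|\lesssim\jb x^{-4}*(|\pa_xu|+\eps|g|_3)+\mathsf e$.

Let $\bar v(t)=\int_{(t-1)_+}^t|\pa_xu|\,ds$. The supremum of $|\pa_xu|$ over a unit space-time cell is bounded by the integrals over the cell of $|\pa_xu|$, $|\pa_x^2u|$, $|\pa_t\pa_xu|$ and $|\pa_t\pa_x^2u|$. For $t\le1$ we simply have $(\pa_xu)^*=\mathsf e$. Since $u$ has bounded frequencies, we conclude that
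\[
g^*+(\pa_xu)^*\lesssim\mathcal T(\bar v+\eps g^*)+\mathsf e .
\]
Except for the constant inside $\mathsf e$, the constants here do not depend on the solution. So the term $\eps g^*$ can be absorbed, by the discrete Gronwall inequality. Define
\[
\rho=\jb x^{-4}*\big(g^*+(\pa_xu)^*\big)+e^{-ct}\jb x^{-3/2},
\]
with $c$ so small that $\mathsf e\lesssim\rho^2$. We have shown that
\begin{equation}\label{rhoBE}
\|g^*(t)\|_p+\|\rho(t)\|_p\lesssim\int_0^te^{-c(t-s)}\|\pa_xu(s)\|_p\,ds+e^{-ct},\qquad1\le p\le\infty .
\end{equation}
This gives \eqref{FMu}, because $F-\M_u=h_1+\M^{1/2}g$. It also gives (A2), because $\|\pa_xu\|_\infty\lesssim\|u\|_\infty$.

Next, the definition of $\rho$ implies
\[
|g(y)|_3+|\pa_xu(y)|+|u(y)-u(x)|\lesssim\jb{x-y}^4\rho(x).
\]
The kernels in \eqref{RBE} decrease rapidly. Hence $|\cR|\lesssim(|u|+\rho)\rho$, and (A1) holds.

\smallskip\noindent\emph{Step 4: the energy inequality.}
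Let $\mathcal S(u)=\int(\M_u\log(\M_u/\M)-\M_u+\M)\,d\xi$. This is an entropy for the Euler flux $\mathcal F$, and $\mathcal S(u)=\frac12|u|^2+O(|u|^3)$. The equation in (A1) reads
\[
\pa_tu+\pa_x\mathcal F(u)=(\sigma(D)+\Lambda\pa_x)u+\pa_x\cR .
\]
Multiply it by $\nabla\mathcal S(u)$ and integrate by parts. By \eqref{sigma} and the smallness of $\|u\|_\infty$,
\[
\frac d{dt}\int\mathcal S(u)\,dx+c_*\|\pa_xu\|_2^2\lesssim\big(\|u\|_\infty+\|\rho\|_\infty\big)\|\rho\|_2^2
\]
for some $c_*>0$. Put
\[
Y(t)=\int_0^te^{-c(t-s)}\|\pa_xu(s)\|_2^2\,ds+e^{-ct}.
\]
Then $\|\rho\|_2^2\lesssim Y$ by \eqref{rhoBE}, and $Y'=-cY+\|\pa_xu\|_2^2$. By (A2), for large $t$,
\[
\frac d{dt}\Big(\int\mathcal S(u)\,dx+c_*Y\Big)+\frac{cc_*}2\,Y\le0 .
\]
On bounded time intervals, $\|u\|_2^2+Y$ is bounded above and below by positive constants. So (A3) follows.
\end{proof}

\subsection{Reduction of the Navier--Stokes system}

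\begin{proposition}\label{prop:NS}
Let $\omega$ be as in Theorem \ref{thm2}. There is an admissible flow $\tilde u$ with mass $m$ such that $\|\omega(t)-\tilde u(t)\|_1\lesssim(1+t)^{-1/2}\log(2+t)$.
\end{proposition}

\begin{proof}
The linearized system has the symbol $\mathsf A(\eta)=-i\eta(\Lambda-i\eta\mathcal A(0))$. The $\la_j$ are distinct. So for small $\delta$ and $|\eta|\le2\delta$ there is a smooth invertible matrix $\mathsf P(\eta)$, with $\mathsf P(0)=I$ and $\mathsf P(-\eta)=\overline{\mathsf P(\eta)}$, such that $\mathsf P\mathsf A\mathsf P^{-1}$ is diagonal. Its entries $\tilde\sigma_j$ satisfy \eqref{sigma}. Put
\[
\tilde u=(\chi\mathsf P)(D)\omega,\qquad\rho=\jb x^{-4}*|\pa_x\omega|,\qquad Y=\|\pa_x\omega\|_{H^3}^2,\qquad
\mathsf N=\cN(\omega)+(\mathcal A(\omega)-\mathcal A(0))\pa_x\omega .
\]
Then
\[
\pa_t\tilde u=\tilde\sigma(D)\tilde u+\pa_x(\chi\mathsf P)(D)\mathsf N .
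\]
By the remark at the start of this section, $|\omega-\tilde u|\lesssim\rho$ and $|(\chi\mathsf P)(D)\mathsf N-\cN(\tilde u)|\lesssim(|\tilde u|+\rho)\rho$. This is (A1).

Since $\|\omega\|_{H^4}^2\approx\|\tilde u\|_2^2+Y$, property (A3) is \eqref{NSenergy}. The equation gives $|\frac d{dt}\|\pa_x\omega\|_2^2|\lesssim Y$, and $Y$ is integrable. Hence $\|\pa_x\omega\|_2\to0$, which implies (A2). So $\tilde u$ is admissible, and Theorem \ref{thm:waves} gives $\|\omega\|_{H^4}^2\lesssim(1+t)^{-1/2}$.

For the low frequencies, $\chi(D)\omega-\tilde u=(\mathsf P^{-1}-I)(D)\tilde u$. Its $L^1$ norm is $\lesssim\|\pa_x\tilde u\|_1$, which is bounded by \eqref{decay}.

For the high frequencies we use the Shizuta--Kawashima estimate \cite{SK}: $|e^{t\mathsf A(\eta)}|\le Ce^{-ct}$ for $|\eta|\ge\delta/2$. Duhamel's formula then gives $|\pa_\eta e^{t\mathsf A(\eta)}|\lesssim\jb\eta te^{-ct}$ there. So the symbol $\jb\eta^{-2}(1-\chi)e^{t\mathsf A}$ has norm $\lesssim e^{-ct/2}$ in $H^1_\eta$. Therefore $(1-\chi(D))e^{t\mathsf A(D)}$ maps $W^{2,1}$ to $L^1$ with norm $\lesssim e^{-ct/2}$. Since $\|\pa_x\mathsf N\|_{W^{2,1}}\lesssim\|\omega\|_{H^4}^2$, we obtain $\|(1-\chi(D))\omega\|_1\lesssim(1+t)^{-1/2}$.
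\end{proof}

\subsection{Proof of the main theorems}
Existence, uniqueness and the uniform bound follow from Lemma \ref{lem:local} and Proposition \ref{prop:large}. On bounded time intervals all the stated estimates follow from Lemma \ref{lem:local} and Proposition \ref{prop:NS}. So let $t$ be large, and let $u$ and $t_0$ be as in Proposition \ref{prop:BE}. By \eqref{FMu} and \eqref{decay},
\begin{equation}\label{final}
\|F(t)-\M_{u(t-t_0)}\|_{1,k-4}\lesssim t^{-1/2}\log t,\qquad\|F(t)-\M_{u(t-t_0)}\|_{\infty,k-4}\lesssim t^{-1/2}.
\end{equation}
Together with \eqref{decay}, this gives \eqref{main1} for $p=1$ and $p=\infty$, and hence for all $p$.

By \eqref{decay}, $\|u(t-t_0)-u(t)\|_1\lesssim t^{-1/2}\log t$. So the first bound in \eqref{final} also holds with $u(t)$ in place of $u(t-t_0)$. Moreover,
\[
\Big\|\M_u-\M-\M^{1/2}\sum_ju_jE_j\Big\|_{1,k-4}\lesssim\|u\|_2^2\lesssim t^{-1/2}.
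\]
Now \eqref{main2} follows from \eqref{utheta}.

Suppose that $m_j\ne0$ for some $j$. Then $|\theta_j|$ has integral at least $c$ over $\{|x-\la_jt|\le\sqrt t\}$. By \eqref{main2}, the same is true of $|F-\M|_{k-4}$ for large $t$. H\"older's inequality gives the lower bound in \eqref{main1}. This proves Theorem \ref{thm1}.

Finally, let $\tilde u$ be as in Proposition \ref{prop:NS}. The admissible flows $u$ and $\tilde u$ have the same mass. Therefore, by Theorem \ref{thm:waves},
\[
\|F-\M_\omega\|_{1,k-4}\lesssim\|F-\M_u\|_{1,k-4}+\|u-\tilde u\|_1+\|\tilde u-\omega\|_1\lesssim t^{-\frac12+\delta_0}.
\]
This proves Theorem \ref{thm2}. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:gain}}
We use Carleman's representation
\begin{equation}\label{carleman}
Q^+(F,G)(\xi)=2\int_{\R^3}\frac{F(\xi+y)}{|y|}\int_{z\perp y}G(\xi+z)\,dz\,dy .
\end{equation}
The measure on the pairs $(y,z)$ is $2\delta(y\cdot z)\,dy\,dz$, which is symmetric in $y$ and $z$. Call $y$ \emph{slow} if $\jb{\xi+y}\le\jb\xi/k$, and likewise for $z$. Let $\mathsf W$ denote either $w_k$ or the weight $W$ in (ii).

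Suppose that $y$ is slow. Then $|y|\ge\jb\xi/2$. The plane $\xi+y^\perp$ lies at a distance $\varrho$ from the origin, with $\varrho^2\ge|\xi|^2-|\xi+y|^2$. So $\jb\varrho^2\ge(1-k^{-2})\jb\xi^2$. The integral of $\jb\cdot^{-n}$ over this plane is $2\pi\jb\varrho^{2-n}/(n-2)$. Taking $n=k$ or $n=k-4$, we get
\[
\frac1{|y|}\int_{z\perp y}\mathsf W(\xi+z)\,dz\le\frac Ck\,|y|\,\mathsf W(\xi),
\]
with an absolute constant $C$. Hence, for any $F\ge0$,
\begin{equation}\label{slow}
\text{the slow $y$ contribute at most }\ \frac Ck\,\nu_F\mathsf W\ \text{ to }Q^+(F,\mathsf W).
\end{equation}

Suppose next that neither $y$ nor $z$ is slow. Then $\mathsf W(\xi+z)\le C_k\mathsf W(\xi)$. The integral of $\mathsf W(\xi+z)$ over the $z\perp y$ that are not slow is at most $C_k\jb\xi^2\mathsf W(\xi)$. The integral of $w_k(\xi+y)/|y|$ over the $y$ that are not slow is at most $C_k\jb\xi^{2-k}$. Hence
\begin{equation}\label{fast}
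\text{these pairs contribute at most }\ C_k\mathsf W\ \text{ to }Q^+(w_k,\mathsf W).
\end{equation}

Part (i) follows from \eqref{slow}, \eqref{fast} and symmetry.

For (ii), note that $\nu_W\le C_k\jb\xi(1+a)^{-3}$ and $a+\jb\xi\le(1+a)\jb\xi$. So $\nu_Ww_k\le C_kW$, which gives the bound on $\nu_gF$. If the argument of $F$ is slow, use \eqref{slow} with $\mathsf W=W$. If the argument of $g$ is slow, use \eqref{slow} with $\mathsf W=w_k$ and with $g$ in place of $F$; this gives $CK\nu_Ww_k\le C_kKW$. The other pairs are covered by \eqref{fast}. For $Q^+(g,g)$, we bound a slow factor by $W$ and the other factor by $Kw_k$, so that only the last two cases occur.

For (iii), by \eqref{slow} it remains to treat the pairs in which neither $y$ nor $z$ is slow. On these pairs $w_k(\xi+y)$ and $w_k(\xi+z)$ are at most $k^kw_k(\xi)$. By symmetry we may assume $|z|\le|y|$. Let $0<\eps'<1/2$.

Consider first the pairs with $|z|\le\eps'|y|$, or with $|y^1|,|z^1|\le\eps'|y|$. For fixed $y$, these $z$ fill an area of at most $C\eps'|y|^2$ in $y^\perp$. So they contribute at most $Ck^k\eps'K\nu_Fw_k$. Choose $\eps'$ so that $Ck^k\eps'\le\eps$.

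After exchanging $y$ and $z$ if necessary, each remaining pair satisfies
\[
\eps'\le|z|/|y|\le1/\eps',\qquad|y^1|\ge\eps'|y| .
\]
On these pairs we use $F(\xi+y)\le Nw_k(\xi+y)+(F-Nw_k)_+(\xi+y)$. For the first term we integrate in $y$ first, over a disc of radius $|z|/\eps'$. This gives $C_{k,\eps}N\nu_Fw_k$. For the second term we integrate in $z$ first, over a disc of radius $|y|/\eps'$. This gives
\[
C_{k,\eps}Kw_k\int|y^1|\,(F-Nw_k)_+(\xi+y)\,dy,
\]
and (iii) follows. \qed

\end{document}
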